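# Wandering domains for finitely generated polynomial semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hinkkanen and Martin conjectured that Sullivan's no wandering domains theorem holds for every finitely generated rational semigroup. We disprove this with an explicit pair of hyperbolic quadratic polynomials. For any number $N\ge2$ of generators and any degrees at least two, the counterexamples form a set of full Hausdorff dimension in parameter space. We also locate the obstruction: Sullivan's theorem holds unless the postcritical set meets the overlap of the preimages of the Julia set under two different generators. One such point is enough for it to fail.

## 1. Introduction

Let $G=\langle f_1,\dots,f_N\rangle$ be the semigroup generated under composition by rational maps of degree at least two. Its Fatou set $F(G)$ is the largest open subset of $\widehat{\mathbb C}$ on which $G$ is normal. Its Julia set is $J(G)=\widehat{\mathbb C}\setminus F(G)$.

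For a component $U$ of $F(G)$ and $g\in G$, let $U_g$ be the component containing $g(U)$. Following Hinkkanen and Martin [HM], we call $U$ a **wandering domain** if $\{U_g:g\in G\}$ is infinite. We call $U$ **periodic** if $U_g=U$ for some $g\in G$.

### Previous results

For one generator, Sullivan [Su] proved that there are no wandering domains. There are also only finitely many periodic components.

In the paper that founded the theory of rational semigroups, Hinkkanen and Martin [HM] extended Sullivan's theorem to nearly abelian semigroups. They also constructed *infinitely* generated polynomial semigroups with wandering domains, including wandering domains that return to themselves. They conjectured that a *finitely* generated rational semigroup has no wandering domain.

Sumi [S1, S2] proved no wandering domain theorems under hyperbolicity, sub-hyperbolicity and semi-hyperbolicity hypotheses; see the survey [S3, §3.4]. The measure theory and potential theory of one map have since been extended to finitely generated semigroups (see [Lo] and its references). To our knowledge the conjecture has remained open, even for two quadratic polynomials.

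Recently Ye [Ye] gave a new proof of Sullivan's theorem using hyperbolic area. Prochorov, Rempe and Waterman [PRW] extended it to a single locally defined map.

### New results

**Theorem A.** *Let $R\ge200$ be real, and put*
$$h(z)=\tfrac{10}{3}z(1-z),\qquad f(z)=1+\tfrac3{10}(z-1)+R(z-1)^2 .$$

1. *The semigroup $\langle f,h\rangle$ has a wandering domain $U$. The components $U_{f^n}$, $n\geq1$, are pairwise distinct.*
2. *There is a real quadratic polynomial $g$ such that $\langle f,g,h\rangle$ has an infinite family of Fatou components, each of which is mapped into every member of the family by some element of the semigroup. These components are both wandering and periodic.*

So the conjecture is false, and finiteness of the number of periodic components fails too.

The example has a resonance: the multipliers $3/10$ and $10/3$ are reciprocal. Wandering domains are much more plentiful than such algebraic coincidences.

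**Theorem B.** *Let $N\ge2$ and $d_1,\dots,d_N\ge2$. In each of the spaces*
$$\mathrm{Poly}_{d_1}\times\dots\times\mathrm{Poly}_{d_N},\qquad \mathrm{Rat}_{d_1}\times\dots\times\mathrm{Rat}_{d_N},$$
*the set of tuples generating a semigroup with a wandering domain has Hausdorff dimension equal to the real dimension of the whole space.*

For the positive result, let $P(G)$ be the postcritical set, that is, the closure of the set of critical values of all elements of $G$. Define the **overlap set** of the generators by
$$O=\bigcup_{i\ne j}f_i^{-1}(J(G))\cap f_j^{-1}(J(G)).$$

**Theorem C.** *If $P(G)\cap O\cap\partial J(G)=\emptyset$, then $G$ has no wandering domain. This is sharp: for all $R\geq200$ outside a meagre set, the semigroup in Theorem A(1) has $P(G)\cap O=\{1\}$.*

Theorem C contains Sullivan's theorem ($N=1$) and the hyperbolic case ($P(G)\cap J(G)=\emptyset$). It also proves the conjecture under the separation condition $O=\emptyset$, with no assumption on critical orbits. Its proof uses the area method of [Ye, PRW].

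In Section 6 we add a short proof of Londhe's conjecture [Lo, Conjecture 1.9] on the external field of a polynomial semigroup.

### Standard facts

We write $D(x,r)$ for an open Euclidean disc and $\dim$ for Hausdorff dimension. For the iteration of one map we refer to [Mi]. We use the following facts from [HM].

- The set $F(G)$ is forward invariant, and $F(G)\subset F(g)$ for all $g\in G$.
- The set $J(G)$ is perfect, and the repelling fixed points of elements of $G$ are dense in it.
- An open set that omits three points and is mapped into itself by every generator lies in $F(G)$. This is Montel's theorem.

## 2. Proof of Theorem A

The map $f$ pushes a disc towards the point $1\in J(h)$. We place the disc so that its images lie in smaller and smaller Fatou components of $h$, and all other compositions are harmless. Peters and Vivas [PV] used a resonance of the same kind to construct wandering Fatou discs for skew products.

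Put $\mu=10/3$, $q=5/6$, $I=[0,q]$, and
$$T=\{|z|>2\}\cup\{\infty\},\qquad E=\{|z-1|>1/7\}\cup\{\infty\}.$$
Then $I\cup\overline T\subset E$ and $h(\overline T)\subset T$. If $r=|z-1|>1/7$, then $|f(z)|\ge200r^2-\frac3{10}r-1>2$. Hence
$$f(E)\subset T.\tag{2.1}$$

**The dynamics of $h$.** We have $h([0,1])=I$. The fixed points $0$ and $7/10$ are repelling, with multipliers $\mu$ and $-4/3$. The 2-cycle $\Gamma$ has multiplier $4+2\mu-\mu^2=-4/9$. It therefore attracts the critical point $1/2$. This critical point is not periodic, because $\Gamma$ is not superattracting.

Let $\Phi$ be the entire Poincaré function of $h$ at $0$:
$$\Phi(\mu w)=h(\Phi(w)),\qquad\Phi(0)=0,\qquad\Phi'(0)=1.$$
It is real on $\mathbb R$, and $\Phi([0,\infty))\subset I$. Since $h(x)\ge5x/3$ on $[0,1/2]$, there is a least $w_0>0$ with $\Phi(w_0)=1/2$. Since $\Phi(\mu w_0)=q$, there is also $w_1>0$ with $\Phi(w_1)=7/10$.

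The points $p_j=\Phi(\mu^jw_0)\in I$ tend to $0$ as $j\to-\infty$ and to $\Gamma$ as $j\to+\infty$. Only $p_1$ equals $q$. Indeed, $p_j\le1/2$ for $j\le0$, and $p_j=q$ with $j\ge2$ would make $1/2$ periodic. Likewise $q\notin\Gamma$. So there is $b\in(0,1/50)$ with $|p_j-q|\ge2b$ for all $j\ne1$.

The family $\{\Phi(\mu^j\,\cdot)\}_{j\in\mathbb Z}$ is equicontinuous at $w_0$. Choose a disc $\Delta$ centred at $w_0$ such that $\Phi(\Delta)$ lies in the basin of $\Gamma$ and
$$\Phi(\mu^j\Delta)\subset D(p_j,b)\subset E\qquad(j\in\mathbb Z).\tag{2.2}$$

**The discs.** Let $\psi$ be the local linearizing map of $f$ at $1$, normalized by
$$f(\psi(w))=\psi(w/\mu),\qquad\psi(0)=1,\qquad\psi'(0)=-1.$$
It is real on the real axis. Near $0$ write $1-\psi=\Phi\circ\chi$, where $\chi(w)=w+O(w^2)$. Then
$$\chi_l(w):=\mu^l\chi(\mu^{-l}w)=w+O(\mu^{-l})\quad\text{on }\Delta .$$
Since $h(1-z)=h(z)$, for large $l$, all $w\in\Delta$ and all $n\ge1$ we have
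$$h^n(\psi(\mu^{-l}w))=\Phi(\mu^{n-l}\chi_l(w)).\tag{2.3}$$

Fix a large integer $m$. For $l\ge m$ put
$$U_l=\psi\big(\mu^{-l}D(w_0,\mu^{-m})\big),\qquad x_l=\psi(\mu^{-l}w_0).$$
Then $f(U_l)=U_{l+1}$, $U_l\subset D(1,1/10)$, $x_l\in(0,1)$ and $x_l\to1$. Moreover
$$\chi_l\big(D(w_0,\mu^{-m})\big)\subset D(w_0,C\mu^{-m})\subset\Delta,\tag{2.4}$$
with $C$ independent of $l$ and $m$. By (2.2)–(2.4), $U_l$ lies in the basin of $\Gamma$, and
$$h^n(U_l)\subset D(p_{n-l},b)\subset E\qquad(n\ge1).\tag{2.5}$$

Consider the open set
$$W=T\cup\bigcup_{l\ge m}\bigcup_{n\ge0}h^n(U_l)\subset F(h).$$
It is mapped into itself by $h$. By (2.1) and (2.5), it is also mapped into itself by $f$. Hence $W\subset F(\langle f,h\rangle)$.

**The components are distinct.** A bounded Fatou component of $h$ that meets $\mathbb R$ is simply connected and symmetric about $\mathbb R$, so it meets $\mathbb R$ in an interval. The points $1-\Phi(\mu^{-j}w_1)$, $j\geq1$, are iterated preimages of $7/10$. They lie in $J(h)$ and tend to $1$ from the left. So each Fatou component of $h$ contains only finitely many of the points $x_l$.

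Let $V_l$ be the component of $F(\langle f,h\rangle)\subset F(h)$ containing $U_l$. We have shown that there are infinitely many different $V_l$. Since $f(V_l)\subset V_{l+1}$, any repetition would make the sequence $(V_l)$ eventually periodic. So the $V_l$ are pairwise distinct. This proves (1).

**Returning domains.** Put $g(z)=x_m+4b^{-2}(z-q)^2$. It maps the complement of $D(q,b)$ into $T$. By (2.5), all the sets making up $W$ avoid $D(q,b)$, except the sets $h^{l+1}(U_l)$.

The function $\Phi(\mu w)=h(\Phi(w))$ has a critical point at $w_0$. So (2.3) and (2.4) give $|z-q|=O(\mu^{-2m})$ on $h^{l+1}(U_l)$. Hence $|g(z)-x_m|=O(\mu^{-4m})$ there, with constants independent of $l$ and $m$. On the other hand, $U_m\supset D(x_m,\frac12\mu^{-2m})$. For $m$ large we conclude that
$$g(h^{l+1}(U_l))\subset U_m\qquad(l\ge m).$$

Thus $g(W)\subset W$ and $W\subset F(\langle f,g,h\rangle)$. As before, the $U_l$ lie in pairwise distinct components. The element $f^{l'-m}\circ g\circ h^{l+1}$ maps $U_l$ into $U_{l'}$. This proves (2). ∎

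## 3. Wandering domains without resonance

Call a rational map $h$ **admissible** if:

- it is hyperbolic;
- it has Fatou components of arbitrarily small diameter;
- $h(\overline T)\subset T$ for some set $T=\{|z|>L\}\cup\{\infty\}$.

For a rational map $f$ and $a\in\mathbb C$, write $f_a(z)=a+f(z-a)$.

**Theorem 3.1.** *Let $h$ be admissible and let $0<s<\dim J(h)$. There is $\theta\in(0,1)$ with the following property. Let $f,g_1,\dots,g_p$, with $p\ge0$, be rational maps of degree at least two such that*
$$\begin{gathered}f(0)=0,\qquad0<|f'(0)|<\theta,\qquad|g_j(0)|>2L,\\ |f|>2L\ \text{ and }\ |g_j|>2L\quad\text{on }\{|z|\ge\theta\}\cup\{\infty\}.\end{gathered}\tag{3.1}$$
*Then the set of $a\in J(h)$ for which $\langle h,f_a,(g_1)_a,\dots,(g_p)_a\rangle$ has a wandering domain has Hausdorff dimension at least $s$.*

In this section, $J=J(h)\subset D(0,L)$, $\alpha=\dim J$ and $\Lambda_n(x)=|(h^n)'(x)|$. We use four standard properties of hyperbolic maps [Mi, §19], [PU].

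**(H1)** There are $c\in(0,1]$ and $B\geq\kappa>1$ with $c\kappa^n\le\Lambda_n\le B^n$ on $J$.

**(H2)** There is $\rho>0$ such that, for $x\in J$, $n\ge0$ and $z,w\in\overline D(x,\rho/\Lambda_n(x))$,
$$\tfrac12\Lambda_n(x)|z-w|\le|h^n(z)-h^n(w)|\le2\Lambda_n(x)|z-w|.$$
This is Koebe's distortion theorem applied to inverse branches.

**(H3)** The forward orbit of a compact subset of $F(h)$ stays at a positive distance from $J$.

**(H4)** There is a measure on $J$ that gives mass comparable to $r^\alpha$ to every disc $D(x,r)$ with $x\in J$ and $r\le\rho$.

### Translating a Julia point into a small Fatou component

**Lemma 3.2.** *There is an integer $K_0\geq1$ such that every disc $D(x,r)$ with $x\in J$ and $r\le\rho$ contains the closure of a Fatou component that contains a disc of radius $r/K_0$.*

*Proof.* Suppose $\Lambda_n(x)r\le\rho$. By (H2), $h^n$ maps $D(x,r)$ univalently onto a set containing $D(h^n(x),\Lambda_n(x)r/2)$. If the closure of a Fatou component lies in this image, its pullback is a connected open subset of $F(h)$ with boundary in $J$. So the pullback is again a Fatou component.

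Take a component of diameter less than $\rho/4$ and a point $y$ on its boundary. For every $n_0$, the preimages of $y$ of order at least $n_0$ are dense in $J$. Pulling back, we see that every disc centred on $J$ contains the closure of a Fatou component.

By compactness there is $b>0$ such that every disc of radius $\rho/(2B)$ centred on $J$ contains the closure of a component that contains a disc of radius $b$.

Given $x$ and $r$, choose $n$ with $\rho/B<\Lambda_n(x)r\le\rho$. Pull back such a component from $D(h^n(x),\rho/(2B))$. By (H2), the pullback contains a disc of radius $b/(2\Lambda_n(x))\ge br/(2\rho)$. ∎

Put $K=4K_0$ and $\varepsilon=1/(4K)$.

**Lemma 3.3.** *Let $x\in J$ and $\delta\in\mathbb C$, with $0<K|\delta|\le\rho$. There is $y\in J$ such that $\overline D(y,\varepsilon|\delta|)\subset D(x,K|\delta|)$ and $D(y+\delta,2\varepsilon|\delta|)$ lies in a Fatou component of diameter at most $K|\delta|$.*

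*Proof.* Lemma 3.2 gives a component $V$ with $\overline V\subset D(x,K|\delta|/2)$ that contains a disc $D(z_0,2|\delta|)$. Let $d(z)=\operatorname{dist}(z,\mathbb C\setminus V)$. It suffices to find $y\in\partial V$ with $d(y+\delta)\ge2\varepsilon|\delta|$.

Suppose there is no such point. Comparing $z\in V$ with a nearest point of $\partial V$ gives
$$d(z+\delta)\le d(z)+2\varepsilon|\delta|\qquad(z\in V).$$
Also, $d(z)>|\delta|$ implies $z-\delta\in V$. Induction now gives
$$d(z_0-j\delta)\ge(2-2\varepsilon j)|\delta|\qquad(0\le j\le2K).$$
So $z_0-2K\delta\in V$. This contradicts $\operatorname{diam}V\le K|\delta|$. ∎

### A Cantor set of good points

The next construction is in the spirit of those of Pollington [Po] and de Mathan [dM] for lacunary sequences.

**Proposition 3.4.** *Let $0<s<\alpha$. There are $\eta>0$ and $\theta_0\in(0,1)$ with the following property. Let $(\delta_m)_{m\ge1}$ be nonzero complex numbers with $|\delta_1|\le\theta_0$ and $|\delta_{m+1}|\le\theta_0|\delta_m|$. Then there is a compact set $A\subset J$ with $\dim A\ge s$ such that every $a\in A$ satisfies:*

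1. *$|h^k(a)-a|\ge\eta$ for all $k\ge1$;*
2. *for every $m$, the disc $D(a+\delta_m,\varepsilon|\delta_m|)$ lies in a Fatou component of diameter at most $K|\delta_m|$.*

*Proof.* **Constants.** Fix $t\in(s,\alpha)$ and put $\sigma=\rho/2$. Fix a strictly preperiodic point $x_0\in J$, and let $d_0=\min_{k\ge1}|h^k(x_0)-x_0|>0$.

By (H4) there is $c_1>0$ with the following property. If $M\ge8$, $y\in J$ and $r\le\rho$, then $J\cap D(y,r/2)$ contains at least $c_1M^\alpha$ points at mutual distances at least $4r/M$.

Choose $M\geq8$ so large that, with $Q=KM/\varepsilon$ and $b=\lceil M^t\rceil$,
$$\frac\rho M\le\frac{d_0}4,\qquad c_1M^\alpha-1-\frac{\log(4MQ/c)}{\log\kappa}\ge b.\tag{3.2}$$
Put
$$r_0=\min\Big\{1,\frac{d_0}4,\frac{\sigma}{4M}\Big\},\qquad\eta=\min\Big\{\frac{d_0}2,\frac{\sigma}{8M^2Q}\Big\}.$$
Finally choose $\theta_0\le\min\{1/Q,r_0/K\}$ so small that $\beta=\log Q/\log(1/\theta_0)$ satisfies $(1-\beta)t\ge s$.

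**Safe discs.** Call $\overline D(x,r)$, with $x\in J$, *safe* if
$$|h^k(z)-z|\ge\eta\quad\text{whenever }z\in J\cap\overline D(x,r),\ k\ge1,\ \Lambda_k(z)r\le\sigma/M.$$
The disc $\overline D(x_0,r_0)$ is safe. Indeed, for such $z$ and $k$, (H2) gives $|h^k(z)-h^k(x_0)|\le\rho/M\le d_0/4$. Hence $|h^k(z)-z|\ge d_0/2$.

*Claim.* Let $\overline D(x,r)$ be safe, with $r\le r_0$. Let $D'=\overline D(y,r')\subset\overline D(x,r)$, with $y\in J$ and $r'\ge r/Q$. Then $D'$ contains $b$ disjoint safe discs of radius $r'/M$.

To prove this, take at least $c_1M^\alpha$ candidate discs of radius $r'/M$ in $D'$, centred on $J$ and separated by gaps of at least $2r'/M$. Since $\overline D(x,r)$ is safe, every unsafe candidate meets one of the sets
$$S_k=\{z\in J\cap D':\ |h^k(z)-z|<\eta,\ \ \Lambda_k(z)r'\le\sigma,\ \ \Lambda_k(z)r>\sigma/M\}.$$

If $z\in S_k$, then (H2), centred at $z$, applies on all of $D'$. Therefore $\Lambda_k(y)r'\in[\sigma/(2MQ),2\sigma]$. By (H1) and the chain rule, at most $1+\log(4MQ/c)/\log\kappa$ of the sets $S_k$ are nonempty.

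For $z,z'\in S_k$ we have $\Lambda_k(z)\ge4$, so
$$2\eta>\big(\tfrac12\Lambda_k(z)-1\big)|z-z'|\ge\frac{\sigma}{4MQr'}|z-z'|.$$
Thus $|z-z'|<r'/M$, and each $S_k$ meets at most one candidate. The claim follows from (3.2).

**Construction.** Level $j$ will consist of $b^j$ disjoint safe discs of a common radius $r_j$. Level $0$ is $\overline D(x_0,r_0)$. We treat the indices $m=1,2,\dots$ in order, keeping $K|\delta_m|\le r_j$ for the first untreated index $m$.

- If $K|\delta_m|\le r_j/M$, apply the claim to each disc of level $j$, with $D'$ the disc itself. Then $r_{j+1}=r_j/M$.
- Otherwise $r_j/M<K|\delta_m|\le r_j$. In each disc of level $j$, take the disc $D'=\overline D(y,\varepsilon|\delta_m|)$ given by Lemma 3.3. Its radius is at least $r_j/Q$, so the claim applies. Then $r_{j+1}=\varepsilon|\delta_m|/M$, and $m$ is now treated. We have $K|\delta_{m+1}|\le r_{j+1}$ because $\theta_0\le1/Q$.

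Let $A$ be the intersection over $j$ of the unions of the discs of level $j$. Since $r_j\to0$, we have $A\subset J$, and every index is eventually treated. Safety gives (1), and Lemma 3.3 gives (2).

**Dimension.** Suppose $m$ indices have been treated on reaching level $j$. Then $r_j\le\theta_0^m$, so $Q^m\le r_j^{-\beta}$. Also $r_j\ge r_0M^{-j}Q^{-m}$. Hence
$$b^{-j}\le M^{-jt}\le r_0^{-t}r_j^{(1-\beta)t}\le r_0^{-t}r_j^s.$$
Give each disc of level $j$ mass $b^{-j}$. A set of diameter $r\in(r_{j+1},r_j]$ meets at most nine discs of level $j$, and $r_j\le MQr$. So its mass is $O(r^s)$. The mass distribution principle gives $\dim A\ge s$. ∎

### Orbits do not return near $a$

**Lemma 3.5.** *Given $\eta>0$, there is $\theta_1>0$ with the following property. Suppose $a\in J$ satisfies $|h^k(a)-a|\ge\eta$ for all $k\geq1$. If*
$$0<|z-a|\le\rho/2\quad\text{and}\quad\operatorname{dist}(z,J)\ge\tfrac\varepsilon4|z-a|,$$
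*then $|h^k(z)-a|\ge\theta_1$ for all $k\ge1$.*

*Proof.* Let $n$ be the largest integer such that $\Lambda_k(a)|z-a|\le\rho/2$ for all $k\le n$. The disc $D(z,\frac\varepsilon4|z-a|)$ lies in $F(h)$. For $k\le n$, applying (H2) to this disc gives
$$\operatorname{dist}(h^k(z),J)\ge\tfrac\varepsilon8\Lambda_k(a)|z-a|\ge\tfrac\varepsilon{16}|h^k(z)-h^k(a)|.\tag{3.3}$$
Since $a\in J$, for $1\le k\le n$ we obtain
$$\eta\le|h^k(a)-a|\le(1+16/\varepsilon)\,|h^k(z)-a|.$$
By maximality, $\Lambda_n(a)|z-a|>\rho/(2B)$. So (3.3) gives $\operatorname{dist}(h^n(z),J)\ge\varepsilon\rho/(16B)$. By (H3), all later iterates stay at a uniform positive distance from $J$, and hence from $a$. ∎

### Proof of Theorem 3.1

Put $\theta=\min\{\theta_0,\theta_1,\operatorname{dist}(J,T)\}$. Let $\lambda=f'(0)$, and let $\psi(w)=w+O(w^2)$ satisfy $f(\psi(w))=\psi(\lambda w)$. For a small $w_0\ne0$ and $m\geq1$ put
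$$\delta_m=\psi(\lambda^mw_0),\qquad U_m=\psi\big(\lambda^mD(w_0,\varepsilon|w_0|/4)\big).$$
If $w_0$ is small enough, then $(\delta_m)$ satisfies the hypothesis of Proposition 3.4, every $|g_j|$ exceeds $2L$ on every $U_m$, and
$$U_m\subset D(\delta_m,\varepsilon|\delta_m|/2)\cap D(0,\rho/2).$$

Let $A$ be given by Proposition 3.4, and let $a\in A$. Consider the open set
$$W=T\cup\bigcup_{m\ge1}\bigcup_{k\ge0}h^k(a+U_m)\subset F(h).$$
Clearly $h(W)\subset W$. Also $f_a(a+U_m)=a+U_{m+1}$ and $(g_j)_a(a+U_m)\subset T$.

Every $z\in a+U_m$ satisfies the hypotheses of Lemma 3.5. So $T$ and the sets $h^k(a+U_m)$ with $k\ge1$ avoid $D(a,\theta)$. By (3.1), $f_a$ and all the $(g_j)_a$ map these sets into $T$.

Thus $W$ is invariant under every generator and lies in the Fatou set of the semigroup. That Fatou set is contained in $F(h)$. So its component containing $a+U_m=f_a^{m-1}(a+U_1)$ has diameter at most $K|\delta_m|$, which tends to $0$. Hence the component containing $a+U_1$ is wandering. ∎

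## 4. Proof of Theorem B

Fix $s\in(0,2)$ and put $d=d_1$.

**Admissible maps with large Julia sets.** We first find an open set of admissible maps $h\in\mathrm{Rat}_d$, containing a polynomial, with a common $L$ and with $\dim J(h)>s$.

The hyperbolic dimension of a rational map is the supremum of the dimensions of its expanding invariant compact sets. Shishikura [Sh, Corollary 3 and (1.3)] proved that it is lower semicontinuous, and that it exceeds $s$ for $z^2+c_0$ with some $c_0$ on the boundary of the Mandelbrot set.

Parameters with periodic critical point accumulate at $c_0$. So there is $p(z)=z^2+c$ with $\dim J(p)>s$ whose critical point has period at least two. Any quadratic polynomial with a finite attracting cycle of period at least two has infinitely many Fatou components, and their diameters tend to zero [Mi, §19].

If $d=2$, let $\tilde p=p$. If $d\ge3$, let $\tilde p=p+\tau z^d$ with $\tau\ne0$ small. The critical point $0$ is still attracted to a cycle. The other finite critical values have modulus comparable to $|\tau|^{-2/(d-2)}$. They lie in the region $|z|\ge3|\tau|^{-1/(d-2)}$, on which $|\tilde p(z)|\ge2|z|$. So $\tilde p$ is hyperbolic.

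Fix $L$ large. Every $h\in\mathrm{Rat}_d$ near $\tilde p$ is hyperbolic, satisfies $h(\overline T)\subset T$, and is uniformly close to $p$ on $D(0,10)$.

The expanding set $J(p)$ persists under small holomorphic perturbations of $p$ near $J(p)$. It moves by a holomorphic motion, so its dimension varies continuously [Sh, §§2–3]. Hence $\dim J(h)>s$.

Finally, $h$ has a quadratic-like restriction with an attracting cycle of period at least two. By the straightening theorem [DH], this restriction is conjugate to a quadratic polynomial near its filled Julia set. So that set has interior components of arbitrarily small diameter. These are Fatou components of $h$, and $h$ is admissible.

**Counting dimensions.** We now work in either the polynomial or the rational parameter space. Let its real dimension be $k+2$.

For each $h$ in the open set just found, Theorem 3.1 holds with $\theta=1/n$ for some $n$. So one value of $\theta$ works for a set $H$ of maps $h$ of positive outer Lebesgue measure.

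For this $\theta$, consider the tuples $(f,g_1,\dots,g_{N-2})$ of degrees $d_2,\dots,d_N$ with $f(0)=0$. Those satisfying (3.1) form an open set $\Omega$. It is nonempty: take $f=\frac\theta2z+Cz^{d_2}$ and $g_j=3L+Cz^{d_{j+2}}$ with $C$ large. So $Y=H\times\Omega$ has positive outer measure in a manifold of real dimension $k$.

Let $S\subset Y\times\mathbb C$ consist of the points $(h,f,(g_j),a)$ for which $h$, $f_a$ and the $(g_j)_a$ generate a semigroup with a wandering domain. By Theorem 3.1, every fibre $S_y$ with $y\in Y$ has dimension at least $s$. Eilenberg's inequality [Fe, 2.10.25] holds for arbitrary sets and gives, in local coordinates,
$$\int^*\mathcal H^{s'}(S_y)\,dy\le C'\,\mathcal H^{k+s'}(S)\qquad(0<s'<s).$$
Hence $\dim S\ge k+s$.

The map $(h,f,(g_j),a)\mapsto(h,f_a,((g_j)_a))$ is locally biholomorphic along $S$, because $a$ is a simple fixed point of $f_a$. So the tuples with a wandering domain form a set of dimension at least $k+s$. Let $s\to2$. ∎

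## 5. Proof of Theorem C

Write $J=J(G)$ and $P=P(G)$. Suppose that $P\cap O\cap\partial J=\emptyset$ and that $V_0$ is a wandering domain. After a conjugation we may assume $\infty\in F(G)$.

### Step 1: a wandering path and its limit set

Join each Fatou component to its images under the generators. Infinitely many components can be reached from $V_0$. By König's lemma, applied to a tree of shortest paths, there are pairwise distinct components $V_n$ and indices $i_n$ with $f_{i_n}(V_n)\subset V_{n+1}$.

Put $g_n=f_{i_{n-1}}\circ\dots\circ f_{i_0}$. Fix $z_0\in V_0$, and let $z_n=g_n(z_0)$. Let $\pi_n:\mathbb D\to V_n$ be a universal covering with $\pi_n(0)=z_n$.

The families $(g_n|_{V_0})$ and $(\pi_n)$ are normal. All their limit functions are constant, because the $V_n$ are disjoint. Let $X$ be the set of accumulation points of $(z_n)$. Since the $V_n$ are distinct, $X\subset\partial J$.

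We claim that $X\subset P$. Otherwise a subsequence of $(z_n)$ converges to the centre of a disc disjoint from $P$. On that disc, take the inverse branches of $g_n$ sending $z_n$ to $z_0$. They are univalent. They omit $P$, which is forward invariant and has at least two points. So they form a normal family. This contradicts the fact that the spherical derivative of $g_n$ at $z_0$ tends to $0$.

It follows that $X\cap O=\emptyset$.

From now on, $i$ ranges over the indices that occur infinitely often in $(i_n)$. Let $X_i$ be the accumulation set of those $z_n$ with $i_n=i$. Then $f_i(X_i)\subset J$, so $X_i$ misses $f_j^{-1}(J)$ for every $j\ne i$. Choose a bounded open neighbourhood $N_i$ of $X_i$, containing no pole of $f_i$, such that
$$z\in N_i\ \text{ and }\ f_j(z)\in J\quad\Longrightarrow\quad j=i.\tag{5.1}$$
Choose also a compact neighbourhood $Z_i\subset N_i$ of $X_i$.

### Step 2: large embedded discs

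This step adapts Baker's argument that wandering domains are eventually simply connected.

All hyperbolic metrics have curvature $-1$. Fix $\ell>0$. Let $\mathbb D_\ell\subset\mathbb D$ be the closed hyperbolic disc of radius $\ell$ about $0$, and put $B_n=\pi_n(\mathbb D_\ell)$. Then $\operatorname{diam}B_n\to0$. By the Schwarz–Pick lemma, $f_{i_n}(B_n)\subset B_{n+1}$.

For large $n$, let $\widehat B_n$ be the union of $B_n$ and its bounded complementary components. Choose $n_0=n_0(\ell)$ such that, for $n\ge n_0$, we have $\widehat B_n\subset Z_{i_n}$ and $V_n$ contains no critical value of a generator. The maximum principle gives $f_{i_n}(\widehat B_n)\subset\widehat B_{n+1}$.

We claim that $\widehat B_n\subset V_n$ for $n\ge n_0$. If not, a bounded complementary component of $B_n$ meets $J$. It then contains a repelling fixed point $y$ of some $g\in G$.

Write $g$ as a word in the generators and apply its letters periodically to $y$. The resulting orbit stays in $J$. By (5.1) and induction, its successive letters are $f_{i_n},f_{i_{n+1}},\dots$. So all iterates of $g$ map $\widehat B_n$ into the bounded set $\bigcup Z_i$. By Cauchy's estimate, this contradicts $|g'(y)|>1$. The claim is proved.

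The continuum $\widehat B_n$ has connected complement, so it has a simply connected neighbourhood in $V_n$. This has two consequences for $n\geq n_0$.

**(a)** Every loop in $B_n$ is contractible in $V_n$. So $\pi_n$ is injective on $\mathbb D_\ell$, and $B_n$ has hyperbolic area $2\pi(\cosh\ell-1)$ in $V_n$.

**(b)** The map $f_{i_n}$ is injective on $B_n$. Indeed, $B_n$ is connected and its image lies in a simply connected domain without critical values.

### Step 3: an area bound independent of $\ell$

This step follows Ye's argument [Ye], with the localization used in [Ye, PRW].

For a finite set $A$ with at least three points, let $\rho_A$ be the hyperbolic density of $\widehat{\mathbb C}\setminus A$, and let $\beta_A=\rho_A^2\,dx\,dy$. The measure $\beta_A$ increases with $A$ and has total mass $2\pi(\#A-2)$.

Take finite unions of the periodic orbits described in Step 2. This gives finite sets $Q_1\subset Q_2\subset\dots\subset J$, with dense union, such that every point of $Q_k$ is mapped into $Q_k$ by some generator. We may assume that each $Q_1\cap N_i$ has at least three points.

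Let $Q=Q_k$. By (5.1),
$$f_i(Q\cap N_i)\subset Q.\tag{5.2}$$
Let $S$ be the finite set of critical values of the generators. Define the positive measure
$$\nu=(\beta_{Q\cup S}-\beta_Q)+\sum_i(\beta_Q-\beta_{Q\cap N_i})|_{Z_i}.$$

*Claim.* The mass of $\nu$ is at most a constant $C$ independent of $k$ and $\ell$.

The first term has mass at most $2\pi\,\#S$. For the others, put $A=Q\cap N_i$ and $u=\log(\rho_Q/\rho_A)\ge0$ on $N_i\setminus A$.

The metric $\rho_A$ dominates $\rho_{Q_1\cap N_i}$, and hence a fixed multiple of the spherical metric. So, for $z\notin A$ in a given compact subset of $N_i$, the $\rho_A$-ball of some fixed radius $d>0$ about $z$ stays in $N_i$. This ball therefore avoids $Q$. The Schwarz–Pick lemma, applied to a universal covering of $\widehat{\mathbb C}\setminus A$ centred at $z$, gives $u(z)\le\log\coth(d/2)$.

Thus $u$ is bounded on compact subsets of $N_i$, uniformly in $k$. Since $\Delta u=\rho_Q^2-\rho_A^2\ge0$, it extends subharmonically across $A$. Fix a nonnegative $\chi\in C_c^\infty(N_i)$ equal to $1$ on $Z_i$. Then
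$$(\beta_Q-\beta_A)(Z_i)\le\int u\,\Delta\chi\,dx\,dy,$$
and the right side is bounded independently of $k$. None of these choices involves $\ell$. This proves the claim.

Let $n\ge n_0$ and $i=i_n$. The map $f_i$ is a covering over the complement of $Q\cup S$. By (5.2) and (b),
$$\beta_{Q\cap N_i}(B_n)\le\beta_{f_i^{-1}(Q\cup S)}(B_n)=\beta_{Q\cup S}(f_i(B_n))\le\beta_{Q\cup S}(B_{n+1}).$$
Therefore
$$\beta_Q(B_n)\le\beta_Q(B_{n+1})+\nu(B_n)+\nu(B_{n+1}).$$
The $B_n$ are disjoint and $\beta_Q$ is finite, so $\beta_Q(B_n)\to0$. Summing over $n\ge n_0$ gives $\beta_{Q_k}(B_{n_0})\le2C$.

Since $\bigcup Q_k$ is dense in $J$, the densities $\rho_{Q_k}$ increase on $V_{n_0}$ to the hyperbolic density of $V_{n_0}$ [Ye, Lemma 2.2]. By (a) and monotone convergence,
$$2\pi(\cosh\ell-1)\le2C.$$
This is false for large $\ell$. The first assertion of Theorem C follows.

### Sharpness

We return to $G=\langle f,h\rangle$ and the notation of Section 2. The finite critical value of $f$ has $f$-orbit $v_n=1-c_n/R$, where
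$$c_0=\tfrac9{400},\qquad c_{n+1}=\tfrac3{10}c_n-c_n^2.$$
The numbers $c_n$ are positive, tend to $0$, and do not depend on $R$.

The closed set $I\cup\overline T\cup\{1\}\cup\{v_n:n\geq0\}$ is invariant under $f$ and $h$ and contains their critical values. So it contains $P(G)$. By (2.1), $I\cup\overline T$ misses $O$.

Next, $I\cap F(h)\subset F(G)$. Indeed, a point of $I\cap F(h)$ has a neighbourhood in $F(h)$ all of whose $h$-iterates lie in $E$. Together with $T$, these iterates form a $G$-invariant open subset of $F(h)$. Since $h(v_n)\in I$, it follows that $v_n\notin O$ whenever $v_n\in F(h)$.

Finally, $J(h)\cap[0,1]$ contains no interval. The iterates of $h$ would be injective on such an interval and would expand it exponentially inside $[0,1]$. So, for $R$ outside a meagre set, every $v_n$ lies in $F(h)$. Then $P(G)\cap O\subset\{1\}$. Equality follows from Theorem A and the first assertion. ∎

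## 6. Londhe's conjecture

In this section, following [Lo], $g_1,\dots,g_N$ are nonconstant polynomials with $D=\sum\deg g_i>N$. Generators of degree one are allowed if they attract $\infty$.

Let $\mu$ be the Dinh–Sibony measure, the limit of the normalized pullbacks of the Fubini–Study form by the words of length $n$. Let $U^\mu$ be its logarithmic potential. Put
$$F=(D-N)^{-1}\sum_i\log|a_i|,$$
where $a_i$ is the leading coefficient of $g_i$.

The proof of [Lo, Theorem 1.6] shows that, whenever $U^\mu$ is continuous, the external field of the generating set is the restriction of $F-U^\mu$ to the Julia set. The following statement therefore proves [Lo, Conjecture 1.9]. It also removes the hypothesis on critical points from [Lo, Theorem 1.6].

**Proposition 6.1.** *The function $F-U^\mu$ is continuous and nonnegative on $\mathbb C$. It is positive exactly at the points with unbounded orbit. In particular, the external field is not identically zero if and only if some point of the Julia set has unbounded orbit.*

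*Proof.* Let $\mathcal Lv=D^{-1}\sum_iv\circ g_i$ and $u_0=\frac12\log(1+|z|^2)$. The function $\mathcal Lu_0-u_0$ is bounded, and $\mathcal L$ contracts the supremum norm by the factor $N/D$. So $\mathcal L^nu_0$ converges uniformly to a continuous function $u\ge0$, with $\mathcal Lu=u$ and $u-u_0$ bounded.

Passing to the limit gives $\Delta u=2\pi\mu$. So $u+U^\mu$ is harmonic on $\mathbb C$ and bounded near $\infty$, hence constant. Comparing the two sides of $\mathcal Lu=u$ at $\infty$ shows that the constant is $F$.

If the orbit of $z$ is bounded, then $u(z)=\mathcal L^nu(z)=O((N/D)^n)$, so $u(z)=0$. If it is unbounded, some word $g$, of length $n$ say, has $u(g(z))>0$. Then $u(z)\ge D^{-n}u(g(z))>0$. ∎

## 7. A remaining question

We have not determined whether the set of tuples in Theorem B has Lebesgue measure zero, or whether it is nowhere dense. We expect both to be true.

## References

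[dM] B. de Mathan, *Numbers contravening a condition in density modulo 1*, Acta Math. Acad. Sci. Hungar. 36 (1980).

[DH] A. Douady and J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985), 287–343.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[HM] A. Hinkkanen and G. J. Martin, *The dynamics of semigroups of rational functions I*, Proc. London Math. Soc. 73 (1996), 358–384.

[Lo] M. Londhe, *Dynamics of polynomial semigroups: measures, potentials, and external fields*, arXiv:2004.02792.

[Mi] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.

[Po] A. D. Pollington, *On the density of sequence $\{n_k\xi\}$*, Illinois J. Math. 23 (1979).

[PRW] N. Prochorov, L. Rempe and J. Waterman, *Absence of bounded-orbit wandering domains*, arXiv:2609.28279.

[PU] F. Przytycki and M. Urbański, *Conformal Fractals: Ergodic Theory Methods*, Cambridge University Press, 2010.

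[PV] H. Peters and L. R. Vivas, *Polynomial skew-products with wandering Fatou-disks*, Math. Z. 283 (2016).

[S1] H. Sumi, *On dynamics of hyperbolic rational semigroups*, J. Math. Kyoto Univ. 37, no. 4, 717–733.

[S2] H. Sumi, *Dynamics of sub-hyperbolic and semi-hyperbolic rational semigroups and skew products*, Ergodic Theory Dynam. Systems 21 (2001), 563–603.

[S3] H. Sumi, *Topics in dynamics of rational semigroups and fibered rational maps*, RIMS Kôkyûroku 1220 (2001), 78–122.

[Sh] M. Shishikura, *The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets*, Ann. of Math. 147 (1998), 225–267. Numbering as in arXiv:math/9201282.

[Su] D. Sullivan, *Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou–Julia problem on wandering domains*, Ann. of Math. 122 (1985), 401–418.

[Ye] Z. Ye, *Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems*, arXiv:2609.23834.
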